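\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\perfd}{\mathrm{perfd}}
\newcommand{\ep}{e_{\perfd}}
\newcommand{\sig}{s_{\perfd}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ann}{\operatorname{Ann}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\title{A gap theorem for singularities of mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The perfectoid signature and the perfectoid Hilbert--Kunz multiplicity
extend the $F$-signature and the Hilbert--Kunz multiplicity to complete
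local domains of mixed characteristic. Each equals $1$ exactly when the
ring is regular. We prove that for singular rings both stay a definite
distance from $1$, and we find the best such distance depending only on
the dimension. Let $c_d$ be the coefficient of $x^d$ in $\sec x+\tan x$.
A singular $d$-dimensional complete local domain of mixed characteristic
with algebraically closed residue field has perfectoid signature at most
$1-c_d$ and perfectoid Hilbert--Kunz multiplicity at least $1+c_d$. This
establishes in mixed characteristic, in every dimension, the numerical
bound conjectured by Watanabe and Yoshida. The proof rests on a second
theorem: after a ramified base change, every singularity contains two
regular curves, and each curve is cut out doubly by a function which
separates it from the other.
\end{abstract}

Let $(R,\m,k)$ be a complete Noetherian local domain of dimension
$d\geq2$, with $k$ algebraically closed. When $R$ has characteristic $p$,
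Huneke and Leuschke \cite{HL} defined the \emph{$F$-signature} $s(R)$ as
the limiting proportion of free summands in $R^{1/p^e}$. For
Cohen--Macaulay $R$ they showed that $s(R)=1$ characterizes regularity.
They deduced this from the corresponding theorem of Watanabe and Yoshida
\cite{WY1} on the Hilbert--Kunz multiplicity $e_{HK}(R)$. Both invariants
are real numbers, so one wants to know how close to $1$ they can be when
$R$ is singular. Write
$$\sec x+\tan x=\sum_{d\geq0}c_dx^d
=1+x+\tfrac12x^2+\tfrac13x^3+\tfrac5{24}x^4+\tfrac2{15}x^5+\cdots,$$
and let $A_{p,d}$ be the $d$-dimensional ordinary double point of
characteristic $p$. Watanabe and Yoshida \cite{WY2} conjectured that
$$e_{HK}(R)\geq e_{HK}(A_{p,d})\geq 1+c_d$$
for singular $R$. The companion conjecture
$s(R)\leq 2-e_{HK}(A_{p,d})$ is made in \cite{JNSWY}. The constant comes
from Gessel and Monsky \cite{GM}, who proved that $e_{HK}(A_{p,d})$ tends
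to $1+c_d$ as $p\to\infty$. Much smaller gaps were obtained by Blickle
and Enescu \cite{BE} and by Aberbach and Enescu \cite{AE}. The first
conjectured inequality was proved for complete intersections in
\cite{ES,CR}, and \cite{PSSY} surveys the results in low dimension. The
second is due to Trivedi \cite{Tr} for large $p$ and to Meng \cite{Me}
in general; see also \cite{Ka}. The analogous problem for the normalized
volume of a complex singularity is solved in \cite{OA}.

The subject of this paper is the same question in mixed characteristic.
Cai, Lee, Ma, Schwede and Tucker \cite{CLMST} replaced the perfection of
$R$ by a perfectoidization in the sense of Bhatt and Scholze \cite{BS}.
This gave a \emph{perfectoid signature} $\sig(R)$ and a \emph{perfectoid
Hilbert--Kunz multiplicity} $\ep(R)$, and they proved that each is $1$ if
and only if $R$ is regular. We know of no earlier result which bounds
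either invariant away from $1$ in arbitrary dimension. Our main result,
Theorem~\ref{main}, says that every singular $R$ of mixed characteristic
satisfies
$$\sig(R)\leq 1-c_d\qquad\text{and}\qquad \ep(R)\geq 1+c_d .$$
Nothing is assumed about $p$ or about ramification, and $R$ need not be
normal or Cohen--Macaulay. Example~\ref{sharp} shows that in no dimension
can $c_d$ be replaced by a larger constant independent of $p$. For a
fixed $p$ and $d\geq4$ we do not determine the exact infimum of $\ep$,
but for odd $p$ we place it between $1+c_d$ and $e_{HK}(A_{p,d})$.

There are two difficulties. First, a general singularity cannot be
deformed to a quadric, so the quadric has to be found elsewhere. We find
it at regular points of $\operatorname{Spec}R$, as the leading form of a
function vanishing doubly along a curve. Theorem~\ref{pair} supplies two
such curves in good relative position. Adjoining roots of parameters, as
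we do there, goes back in this subject to \cite{AE}. Second, the
calculus of Han and Monsky \cite{HM}, which computes the invariants of
quadrics in characteristic $p$, relies on the additivity of Frobenius. We
keep their idea of adding one square at a time and following the Jordan
blocks. In place of their multiplication rules we prove an inequality,
using the monodromy filtration and the Brian\c con--Skoda theorem. The
number $c_d$ then appears as the volume of the zigzag polytope, whose
relation to quadrics in characteristic $p$ was found in \cite{PSSY}.

From now on $R$ has mixed characteristic $(0,p)$, and $W\subseteq R$ is
the ring of Witt vectors of $k$. We write $\ell$ for ordinary length and
$e$ for Hilbert--Samuel multiplicity.

\section{Pairs of curves}

Fix a minimal reduction $(t,w_1,\dots,w_{d-1})$ of $\m$. After changing
$t$ by an element of $\m^2$, we may assume that $p,t$ is part of a system
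of parameters. A \emph{ramification} of $R$ of degree $\mu\geq1$ is a
ring
$$R'=R[[u]]/(t-u^\mu\theta(u)),\qquad \theta\text{ a unit of }W[[u]].$$
It is local, and we denote its maximal ideal by $\n$. By Weierstrass
preparation it is free of rank $\mu$ over $R$. Moreover
$$R'/uR'=R/tR,\qquad R'/\m R'=k[u]/(u^\mu).$$
If $\q$ is a minimal prime of $R'$, then $p$ and $u$ generate an ideal of
height two in $R'/\q$, so $W[[u]]$ embeds in $R'/\q$. The derivative of
$u^\mu\theta$ therefore lies in no minimal prime. Thus $R'$ is
generically \'etale over $R$, and so it is reduced and equidimensional.
It need not be a domain.

A \emph{refinement} of $R'$ is a ring
$R''=R'[[v]]/(u-v^\nu\theta'(v))$ with $\theta'$ a unit of $W[[v]]$. It
is again a ramification of $R$, with $v$ in the role of $u$.

A prime $P$ of $R'$ will be called a \emph{section} if $R'_P$ is regular
and $R'/P$ is a discrete valuation ring of characteristic zero in which
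$u$ is a uniformizer and $t$ generates the extension of $\m$. In that
case $\m R'\subseteq P+(u^\mu)$. Both ideals have colength $\mu$, so
\begin{equation}\label{mu}
P+(u^\mu)=\m R'.
\end{equation}

\begin{thm}\label{pair}
Assume that $R$ is not regular. Then there are a ramification $R'$, of
degree $\mu$ say, two sections $P$ and $P'$, an integer $\delta\geq\mu$,
and elements $f\in P^{(2)}$ and $g\in P'^{(2)}$ such that
$$P+P'=P+(u^\delta)=P+(g)=P'+(u^\delta)=P'+(f).$$
\end{thm}

Sections will be produced by the following lemma.

\begin{lem}\label{refine}
Let $R'$ be a ramification of $R$.
\begin{enumerate}
\item[(1)] If $P$ is a section and $R''$ is a refinement, then $PR''$ is
a section.
\item[(2)] Let $Q$ be a prime of dimension one with $p\notin Q$ and
$R'_Q$ regular. Let $V$ be the normalization of $R'/Q$, and assume that
$\m V=tV$. Then some refinement $R''$ has a section $P$ lying over $Q$
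with $R''/P=V$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The ring $R''/PR''$ is finite free over $R'/P$ and its maximal ideal
is generated by $v$. It is therefore a discrete valuation ring. The prime
$PR''$ has height $d-1$ and is generated by $d-1$ elements after
localizing at it.

(2) Let $v$ be a uniformizer of $V$. Since $V$ has residue field $k$, we
have $V=W[[v]]/(\Phi)$ for an Eisenstein polynomial $\Phi$. Write
$u=v^\nu\theta'(v)$ in $V$, with $\theta'$ a unit of $W[[v]]$. The
derivative of $\Phi$ is nonzero in $V$. Replacing $\theta'$ by
$\theta'+\Phi$ if necessary, we may thus assume that the derivative of
$v^\nu\theta'$ is nonzero in $V$. The resulting refinement $R''$ maps
onto $V$. It is \'etale over $R'$ at the kernel $P$, so $R''_P$ is
regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pair}]
Put $C=\m/(\m^2+(t))$, and let $U\subseteq C$ be the
$(d-1)$-dimensional subspace spanned by the $w_i$. For a section $P$ we
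have $P+(u)=\n$ and $P\cap(u)=uP$. Hence $P/uP=\m/(t)$ and $P/\n P=C$.
Let $N_P\subseteq C$ be the image of $P^{(2)}$. It has codimension $d-1$,
because $P/P^{(2)}$ is free of rank $d-1$ over $R'/P$. Define the
\emph{position} $\pi(P)\in k^{d-1}$ to be the vector of residues of the
elements $w_i/t\in R'/P$. Neither $N_P$ nor $\pi(P)$ changes under
refinement. For $N_P$ this holds because it can only grow and its
codimension is fixed.

Let $P\neq P'$ be sections and put $\delta=\ell(R'/(P+P'))$. Then
$P+P'=P+(u^\delta)=P'+(u^\delta)$, and $\delta\geq\mu$ by (\ref{mu}).
Sending $a\in P$ to the residue of $a/u^\delta\in R'/P'$ defines a
nonzero linear form $\chi_{P,P'}$ on $C$. We claim that
$$\chi_{P',P}=-\chi_{P,P'}.$$
Represent a given class in $C$ by elements $a\in P$ and $a'\in P'$ with
$a-a'=ub$. Write $a=\alpha u^\delta$ in $R'/P'$ and
$a'=\alpha'u^\delta$ in $R'/P$. Then $b=\alpha u^{\delta-1}$ in $R'/P'$
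and $b=-\alpha'u^{\delta-1}$ in $R'/P$. Since $u^{\delta-1}\neq0$ in
$R'/(P+P')$, the claim follows. It is therefore enough to find two
sections such that
\begin{equation}\label{transversal}
\chi_{P,P'}(N_P)\neq0\qquad\text{and}\qquad\chi_{P,P'}(N_{P'})\neq0 .
\end{equation}
Suppose that no ramification has such a pair.

We use the following construction twice. Let $\zeta\in pR'$ be a
nonzerodivisor with $R'[1/\zeta]$ regular. Let $b_i\in R'$ and
$h_i\in w_i-b_it+\m^2R'$ be such that $\zeta,h_1,\dots,h_{d-1}$ is a
system of parameters. Let $Q$ be a minimal prime of $(h)$, and $V$ the
normalization of $R'/Q$. Then $\m V=(t,w)V\subseteq tV+\m^2V$, so
$\m V=tV$. By Lemma~\ref{refine}, some refinement has a section over $Q$,
and its position is the residue of $(b_i)$. Given any $b_i$, prime
avoidance provides such $h_i$. So every point of $k^{d-1}$ is the
position of a section of some refinement.

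We next show that this section can be chosen with $U\cap N_P\neq0$.
Suppose that $P$ has the given position and that $C=U\oplus N_P$. Choose
$b_i$ with $w_i-b_it\in P$, and choose $\zeta$ as above outside $P$.
Since $P^2+(\zeta)$ is $\n$-primary, there are
$h_i\in w_i-b_it+P^2$ such that $\zeta,h$ is a system of parameters. Note
that $P^2\subseteq\m^2R'$ by (\ref{mu}). The $h_i$ form a basis of
$P/P^{(2)}$, so they generate $PR'_P$. Hence $P$ contributes $1$ to the
associativity formula
$$e((h,u);R')=\sum_Q e((h);R'_Q)\,e((u);R'/Q),$$
in which $Q$ runs over the minimal primes of $(h)$. Reducing modulo the
nonzerodivisor $u$ shows that the left side is $e(R)$, and $e(R)\geq2$ by
Nagata's theorem. So $(h)$ has a second minimal prime. After refining we
get a section $P'\neq P$ with the same position, and $h_i\in P\cap P'$.
Thus $\chi_{P,P'}(U)=0$, and consequently $\chi_{P,P'}(N_P)\neq0$. Since
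(\ref{transversal}) fails, $\chi_{P,P'}$ vanishes on $U+N_{P'}$. Counting
dimensions gives $U\cap N_{P'}\neq0$, so $P'$ is a section of the kind we
wanted.

Choose $2d$ points $\pi_1,\dots,\pi_{2d}$ of $k^{d-1}$, no $d$ of which
lie in an affine hyperplane. Refining repeatedly, we obtain in a single
ramification sections $P_j$ of position $\pi_j$ and nonzero elements
$l_j\in U\cap N_{P_j}$. Regard $l_j$ as a linear form on $k^{d-1}$.
Evaluating the elements $w_i-b_it\in P_j$ on $R'/P_{j'}$, for $j'\neq j$,
shows that $\delta=\mu$ for this pair and that
$\chi_{P_j,P_{j'}}(l_j)$ is a nonzero multiple of
$l_j(\pi_{j'}-\pi_j)$. For each $j$ this vanishes for at most $d-2$
indices $j'\neq j$. So (\ref{transversal}) fails for at most $2d(d-2)$ of
the $d(2d-1)$ unordered pairs, a contradiction.
\end{proof}

\section{The perfectoid signature}

We recall the definitions of \cite{CLMST}. Fix a system of parameters
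$p,x_2,\dots,x_d$ of $R$, so that $R$ is finite over
$A=W[[x_2,\dots,x_d]]$. All that follows holds for every such choice, and
we leave it out of the notation. Let $A_\infty$ be the $p$-adic
completion of
$A[p^{1/p^\infty},x_2^{1/p^\infty},\dots,x_d^{1/p^\infty}]$. For a
module-finite extension domain $S$ of $A$, let $S_\perfd$ be the
perfectoidization \cite{BS} of $S\otimes_AA_\infty$. It is a commutative
ring.

Faltings' normalized length $\lambda_\infty$ is defined on
$A_\infty$-modules that are power torsion for the maximal ideal of $A$.
It takes values in $[0,\infty]$ and is additive on short exact sequences.
It is also \emph{continuous}: the length of an increasing union is the
supremum of the lengths. For an ideal $J$ of finite colength in $S$, put
$$\ep(J;S)=\lambda_\infty(S_\perfd/JS_\perfd).$$
Let $E$ be the injective hull of $k$ over $R$, and let $\xi$ generate its
socle.

\begin{defn}
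The \emph{perfectoid Hilbert--Kunz multiplicity} of $R$ is
$\ep(R)=\ep(\m;R)$. The \emph{perfectoid signature} is
$\sig(R)=\lambda_\infty(R_\perfd/I_\infty)$. Here $I_\infty$ consists of
the $z$ for which the map $R\to R_\perfd$, $1\mapsto z$, does not split.
Equivalently, it is the annihilator of
$\xi\otimes1\in E\otimes_RR_\perfd$.
\end{defn}

Two known theorems will be used. The first is the parameter formula and
the transformation rule of \cite{CLMST}.

\begin{thm}\label{known}
Let $S\subseteq T$ be module-finite extension domains of $A$, and let $J$
be an ideal of finite colength in $S$.
\begin{enumerate}
\item[(1)] If $J$ is generated by a system of parameters, then
$\ep(J;S)=e(J;S)$.
\item[(2)] $\ep(JT;T)=[T:S]\,\ep(J;S)$, where $[T:S]$ is the rank.
\end{enumerate}
\end{thm}

The second is a case of the Brian\c con--Skoda theorem for the $p$-adic
completion of the absolute integral closure. It originates with Heitmann
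\cite{He1,He2}. In this form it is proved in \cite{RS}, using \cite{Bh}.

\begin{thm}\label{skoda}
Let $S$ be a complete local domain of mixed characteristic, $I$ an ideal
with two generators, and $x\in S$ an element integral over $I^j$, where
$j\geq1$. Then for each $N$ there is a module-finite extension domain $T$
of $S$ with $x\in(I^{j-1},p^N)T$.
\end{thm}

\begin{thm}\label{main}
Let $R$ be a complete local domain of mixed characteristic and dimension
$d\geq2$, with algebraically closed residue field. If $R$ is not regular,
then
$$\sig(R)\leq1-c_d\qquad\text{and}\qquad\ep(R)\geq1+c_d .$$
\end{thm}

We begin by setting up lengths over a ramification $R'$ of degree $\mu$.
A \emph{cover} of $R'$ is a product $S=\prod_\q S_\q$, taken over the
minimal primes of $R'$, in which $S_\q$ is a module-finite extension
domain of $R'/\q$. Put $M=\prod_\q(S_\q)_\perfd$. For an $M$-module
$N=\prod N_\q$ killed by a power of $\m$, and for an ideal
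$J\subseteq S$ containing a power of $\m$, set
$$\lambda(N)=\sum_\q\frac{\lambda_\infty(N_\q)}{[S_\q:R'/\q]},
\qquad \col(J)=\lambda(M/JM).$$
By Theorem~\ref{known}, the number $\col(J)$ is finite and does not
change when $S$ is enlarged. The same theorem gives $\col(J)=e(J;R')$
for a parameter ideal $J$ of $R'$, and $\col(J)=\mu\,\ep(J;R)$ for an
$\m$-primary ideal $J$ of $R$.

We shall often use two consequences of additivity. For any element $x$,
the function $n\mapsto\lambda(N/x^nN)$ is concave. For $\n$-primary
ideals $J\subseteq J'$ of $R'$,
\begin{equation}\label{lipschitz}
0\leq\col(J)-\col(J')\leq\ell(J'/J)\col(\n).
\end{equation}

By \cite{Ho}, the module $E$ is an increasing union of cyclic modules
$R/J_n$. Let $\Delta_n\in R$ represent $\xi$ in $R/J_n$. In any
$R$-algebra, the annihilator of $\xi\otimes1$ is the increasing union of
the colon ideals $(J_n:\Delta_n)$ formed there. Continuity gives
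\begin{equation}\label{relative}
\sig(R)=\lim_n\bigl(\ep(J_n;R)-\ep((J_n,\Delta_n);R)\bigr).
\end{equation}
Applying the same argument to $M$, we obtain
\begin{equation}\label{basechange}
\col(\m)=\mu\,\ep(R),\qquad
\lambda\bigl(M\cdot(\xi\otimes1)\bigr)=\mu\,\sig(R).
\end{equation}

\begin{lem}\label{generic}
Let $P$ be a section, and let $I$ be a $P$-primary ideal such that
$IR'_P$ is generated by $d-1$ elements. Then
$\col(I,u^n)=n\,\ell(R'_P/IR'_P)+O(1)$.
\end{lem}

\begin{proof}
By prime avoidance there are $h_1,\dots,h_{d-1}\in I$ which generate
$IR'_P$ and are part of a system of parameters of $R'$. Choose $w\in I$
outside the minimal primes of $(h)$ other than $P$. The module $D=I/(h)$
vanishes at $P$, so $D/wD$ has finite length. By Nakayama's lemma
$(w+u^n)D=wD$ for large $n$. Thus $(h,w+u^n)$ is a parameter ideal of
bounded colength in $(I,u^n)$. By (\ref{lipschitz}), the number
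$\col(I,u^n)$ differs by a bounded amount from
$$e((h,w+u^n);R')=\sum_Qe((h);R'_Q)\,e((w+u^n);R'/Q).$$
The term with $Q=P$ is $n\,\ell(R'_P/IR'_P)$. The other terms are
eventually constant.
\end{proof}

We now define the functions which govern a sum of squares. On $[0,1]$ put
$$v_0=1,\qquad v_i(x)=\int_{1-x}^1v_{i-1}(y)\,dy .$$
Each $v_i$ takes values in $[0,1]$ and is $1$-Lipschitz. Put
$\varphi_0(0)=0$ and $\varphi_0=1$ on $(0,1]$, and for $i\geq1$ put
$$\varphi_i(\tau)=\tau+\tfrac12v_i\bigl(2\min(\tau,1-\tau)\bigr).$$
Every $\varphi_i$ is nondecreasing with values in $[0,1]$. For $i\geq1$,
the function $\varphi_i(\tau)-\tau$ is invariant under
$\tau\mapsto1-\tau$, and
\begin{equation}\label{recursion}
\varphi_i(\tau)=\int_{1/2-\tau}^{1/2+\tau}\varphi_{i-1}(y)\,dy
\qquad(0\leq\tau\leq\tfrac12).
\end{equation}
The integral of $v_{d-1}$ is the volume of the set of $x\in[0,1]^d$ with
$x_i+x_{i+1}\geq1$ for all $i$. Replacing $x_i$ by $1-x_i$ for even $i$
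turns this set into $\{x_1\geq x_2\leq x_3\geq\cdots\}$. Its volume is
$c_d$, by Andr\'e's count of alternating permutations. Therefore
\begin{equation}\label{integral}
2\int_0^1(1-\varphi_{d-1}(\tau))\,d\tau=1-c_d .
\end{equation}

The next lemma takes the place of the Han--Monsky calculus. We state it
in an abelian category because it will be applied to sequences of
modules, taken modulo sequences of negligible length.

\begin{lem}\label{squares}
Let $B$ be a commutative ring. Let $\mathcal A$ be a $B$-linear abelian
category with an additive function $\lambda$, with values in
$[0,\infty)$, that vanishes only on zero objects. Let $q=2r$ be a
positive even integer. Let $H_i,F_i\in B$ for $1\leq i\leq m$, put
$F_0=0$ and $z_i=H_i^r$, and assume that
$$F_i^q=z_1^2+\dots+z_i^2,\qquad
F_i^j\in(F_{i-1},H_i)^{j-1}\quad(1\leq j\leq q).$$
Suppose given objects $X(a)$, for $a\in\mathbb Z_{>0}^m$, such that
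$\lambda(X(a))=a_1\cdots a_m$ and
$X(a)/(z_1^{b_1},\dots,z_m^{b_m})X(a)\cong X(b)$ whenever $b\leq a$.
Then $X=X(1,\dots,1)$ satisfies
$$\lambda(X/F_m^jX)\geq\varphi_m(j/q)-2m/q\qquad(0\leq j\leq q).$$
\end{lem}

\begin{proof}
We prove by induction on $i$ that if $a_1=\dots=a_i=1$, then
$$\lambda\bigl(X(a)/F_i^jX(a)\bigr)\geq
\bigl(\varphi_i(j/q)-2i/q\bigr)\lambda(X(a))\qquad(0\leq j\leq q).$$
This is clear when $i=0$ or $j=0$. Let $i\geq1$, fix
$a_{i+1},\dots,a_m$, and put $Y_n=X(1,\dots,1,n,a_{i+1},\dots,a_m)$.
Rescale $\lambda$ so that $\lambda(Y_n)=n$. Abbreviate $F=F_i$,
$G=F_{i-1}$, $H=H_i$ and $z=z_i$, and put
$\kappa_j=\lambda(Y_1/F^jY_1)$.

We first reduce to $j\leq r$. On every $Y_n$ the element $F^q$ acts as
$z^2$. The concave function $j\mapsto\lambda(Y_4/F^jY_4)$ takes the
values $0,2,4$ at $0,q,2q$, so it is linear on this range. For $j\leq q$
it follows that $Y_2/F^jY_2$ has length $2j/q$, and that multiplication
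by $F^{q-j}$ maps it isomorphically onto $F^{q-j}Y_2$. Also
$zY_2\cong Y_1$. Therefore
$$2j/q=\kappa_j+\lambda(zF^{q-j}Y_2)=\kappa_j+1-\kappa_{q-j}.$$
So $\kappa_j-j/q$ is invariant under $j\mapsto q-j$, as is
$\varphi_i(j/q)-j/q$. We may thus assume that $1\leq j\leq r$.

Let $Y=Y_n$ with $n\geq2$. The concave function
$b\mapsto\lambda(Y/H^bY)$ equals $b/r$ at $b=0,r,\dots,rn$, hence for all
$b\leq rn$. Consequently
$$Y^{(b)}:=H^bY/H^{b+r}Y\cong Y_1\qquad(0\leq b\leq r(n-1)).$$
The endomorphism $G$ of $Y$ is nilpotent. Let $\Phi^\bullet$ be its
monodromy filtration \cite[1.6.1]{De}, indexed decreasingly. Thus
$G\Phi^w\subseteq\Phi^{w+2}$, and $G^w$ induces an isomorphism
$\gr^{-w}\to\gr^{w}$ for $w\geq0$. Put $\gamma_w=\lambda(\gr^wY)$, and
define an odd function on $\mathbb Z$ by
$$D(x)=\sum_{w<x}\gamma_w-\sum_{w<-x}\gamma_w .$$
For $x>0$ the map $G^x:\gr^w\to\gr^{w+2x}$ is injective if $w<-x$ and
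surjective if $w\geq-x$. Hence
$\lambda(G^xY)\geq\sum_{w<-x}\gamma_w+\sum_{w\geq x}\gamma_w$. Together
with the inductive hypothesis, this gives
\begin{equation}\label{weights}
D(x)\geq\lambda(Y/G^xY)\geq n\bigl(\varphi_{i-1}(x/q)-2(i-1)/q\bigr)
\qquad(0<x\leq q).
\end{equation}

Filter $Y^{(b)}$ by the images $T^c$ of the subobjects
$$\sum_{\alpha=0}^{r-1}\bigl(H^{b+\alpha}Y\cap\Phi^{c-2\alpha}\bigr).$$
Both $G$ and $H$ carry $T^c$ into $T^{c+2}$, so $F^j$ carries $T^c$ into
$T^{c+2j-2}$. Thus $F^j$ induces a map
$Y^{(b)}/T^c\to Y^{(b)}/T^{c+2j-2}$. Its cokernel is a quotient of
$Y_1/F^jY_1$, so
$$\kappa_j\geq\lambda(T^c/T^{c+2j-2}).$$
Let $\gamma_{\beta,w}$ be the length of the $w$th graded piece of the
filtration induced by $\Phi$ on $H^\beta Y/H^{\beta+1}Y$. On
$H^{b+\alpha}Y/H^{b+\alpha+1}Y$, the subobjects $T^c$ and
$\Phi^{c-2\alpha}$ induce the same subobject. Taking $c=r-j$, we get
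$$\kappa_j\geq\sum_{\alpha=0}^{r-1}\
\sum_{r-j-2\alpha\,\leq\, w\,<\,r+j-2-2\alpha}\gamma_{b+\alpha,w}.$$

Now sum over $0\leq b\leq r(n-1)$. For fixed $\alpha$ the index
$b+\alpha$ misses $r-1$ of the layers $H^\beta Y/H^{\beta+1}Y$, and these
have total length less than $1$. The upper limits of the inner sums are
$j-r,\,j-r+2,\dots,\,j+r-2$, and the lower limits are their negatives. So
$$rn\,\kappa_j\geq D(j-r)+D(j-r+2)+\dots+D(j+r-2)-r .$$
Since $D$ is odd, only the $j-1$ terms $D(x)$ with
$x=r-j+2,\,r-j+4,\dots,\,r+j-2$ survive. Apply (\ref{weights}), divide by
$rn$, and let $n\to\infty$. Because $\varphi_{i-1}$ is nondecreasing, we
find
$$\kappa_j+\frac{2(i-1)}q\geq\frac1r\sum_x\varphi_{i-1}(x/q)
\geq\int_{(r-j)/q}^{(r+j-2)/q}\varphi_{i-1}(y)\,dy .$$
By (\ref{recursion}) the integral is at least $\varphi_i(j/q)-2/q$.
\end{proof}

Call $f\in P^{(2)}$ \emph{nondegenerate} if its class in
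$P^2R'_P/P^3R'_P$ is a nondegenerate quadratic form.

\begin{prop}\label{morse}
Let $P$ be a section and let $f\in P^{(2)}$ be nondegenerate. Let $q$ be
even, and let $F$ be an element of a cover with $F^q=f$. Then
$$\lim_{n\to\infty}\frac{\col(P,F^j,u^n)}{n}\geq
\varphi_{d-1}(j/q)-\frac{2d}q\qquad(0\leq j\leq q).$$
\end{prop}

\begin{proof}
The limit exists by concavity. Put $m=d-1$. Write $f$ as a quadratic form
in a regular system of parameters of $R'_P$, with coefficients in $R'_P$.
Since $2$ is a unit there, the form can be diagonalized. Clearing
denominators gives
$$\sigma f=\alpha_1y_1^2+\dots+\alpha_my_m^2\quad\text{in }R',$$
where $\sigma,\alpha_i\notin P$ and the $y_i\in P$ generate $PR'_P$.

Enlarge the cover so that it contains $\sigma^{1/q}$, the
$\alpha_i^{1/2}$, and elements $H_i$ and $F_i$ with
$$H_i^{q/2}=z_i:=\alpha_i^{1/2}y_i,\qquad F_i^q=z_1^2+\dots+z_i^2,\qquad
F_m=\sigma^{1/q}F .$$
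Put $F_0=0$. Then $F_i^q=F_{i-1}^q+H_i^q$, so $F_i^j$ is integral over
$(F_{i-1},H_i)^j$. By Theorem~\ref{skoda} there is, for each $n$, a
larger cover in which $F_i^j\in(F_{i-1},H_i)^{j-1}+(p^{n^2})$ for all $i$
and all $1\leq j\leq q$. Let $M_n$ and $\lambda_n$ be the ring and the
length attached to this cover. Put $B_n=M_n/p^{n^2}M_n$ and
$B=\prod_nB_n$.

Consider the $B$-linear abelian category of sequences $(X_n)$, where
$X_n$ is a $B_n$-module killed by a power of $\m$ and
$\lambda_n(X_n)=O(n)$. The limit of $\lambda_n(X_n)/n$ along a fixed
nonprincipal ultrafilter is an additive function on it. Let $\mathcal A$
be the quotient by the Serre subcategory on which this function vanishes.

Put $I_a=(y_1^{a_1},\dots,y_m^{a_m})R'_P\cap R'$ and
$X(a)=(B_n/(I_a,u^n)B_n)_n$. If $\n^c\subseteq I_a+(u)$, then
$\n^{cn}\subseteq I_a+(u^n)$, so $p^{n^2}\in I_a+(u^n)$ for large $n$.
Hence $X(a)$ has length $a_1\cdots a_m$ by Lemma~\ref{generic}. An
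element of $R'\setminus P$ acts on the terms of $X(a)$ with cokernels of
bounded length. It is therefore an epimorphism of $X(a)$ in $\mathcal A$,
and by additivity an automorphism. The same then holds for
$\sigma^{1/q}$ and the $\alpha_i^{1/2}$. For $b\leq a$ the module
$I_b/(I_a+(y_1^{b_1},\dots,y_m^{b_m}))$ has finite length, so
(\ref{lipschitz}) gives
$X(a)/(z_1^{b_1},\dots,z_m^{b_m})X(a)\cong X(b)$.

Lemma~\ref{squares} now applies. The length it bounds is the limit in
the statement, because $\col(P,F^j,u^n)$ does not depend on the cover.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $R'$, $\mu$, $P$, $P'$, $\delta$, $f$ and $g$ as in
Theorem~\ref{pair}. Let $y_1,\dots,y_{d-1}\in P$ generate $PR'_P$. By
Nakayama's lemma, adding an integer multiple of $\sum y_i^2$ to $f$
preserves the equality $P'+(f)=P+P'$. All but finitely many of these
multiples make $f$ nondegenerate, since the residue field of $R'_P$ has
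characteristic zero. So we may assume that $f$ is nondegenerate at $P$,
and likewise that $g$ is nondegenerate at $P'$.

Fix an even integer $q$ and a cover containing elements $F$ and $G$ with
$F^q=f$ and $G^q=g$. Let $M$ be the associated ring, and put
$$\fa=\bigcup_n(PM:u^n),\qquad\fa'=\bigcup_n(P'M:u^n),\qquad
Z=M/(\fa+\fa').$$
We shall prove the three inequalities
\begin{align}
\lambda(Z)&\leq\delta\,(1-c_d+O(1/q)),\label{upper}\\
\lambda(Z)&\geq\delta\,(2-\ep(R)),\label{lowerHK}\\
\lambda(Z)&\geq\delta\,\sig(R),\label{lowerS}
\end{align}
where the implied constant depends only on $d$. The theorem follows on
letting $q\to\infty$.

Put $L=M/\fa$ and $T=\fa/PM$. We first check that
$\lambda(T/u^nT)=o(n)$. Since $u$ is a nonzerodivisor on $L$, the module
$T/u^nT$ embeds in $M/(P,u^n)M$. Let $T_b\subseteq T$ be the submodule
killed by $u^b$. Its image lies in the kernel of $u^b$ on $M/(P,u^n)M$.
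That kernel has the same length as the cokernel, which is at most
$\col(P,u^b)$. Hence
$$\lambda(T/u^nT)\leq\col(P,u^b)+n\,\lambda\bigl(T/(T_b+uT)\bigr).$$
By continuity the last length tends to $0$ as $b\to\infty$, and this
proves the estimate. Lemma~\ref{generic} and Proposition~\ref{morse} now
give
\begin{equation}\label{lattice}
\lambda(L/uL)=1,\qquad
\lim_n\frac{\lambda(L/(F^j,u^n)L)}n\geq1-\rho_j,
\end{equation}
where $\rho_j=1-\varphi_{d-1}(j/q)+2d/q$. The same holds for $M/\fa'$,
with $G$ in place of $F$.

To prove (\ref{upper}), note that $G^q$ acts on $L$ as a unit times
$u^\delta$. So $G$ is a nonzerodivisor on $L$, and
$\lambda(L/G^nL)=n\delta/q$. Fix $j$ and put $X_n=F^j(L/G^nL)$. The
function
$$n\mapsto\lambda(X_n)=n\delta/q-\lambda(L/(F^j,G^n)L)$$
is convex. By (\ref{lattice}) its slope at infinity is at most
$\delta\rho_j/q$. Since $GX_n\cong X_{n-1}$, it follows that
$$\lambda(X_n/GX_n)=\lambda(X_n)-\lambda(X_{n-1})\leq\delta\rho_j/q .$$
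As $g\in\fa'$, the module $F^jZ$ is a quotient of $X_q$. This proves the
first of the following inequalities, and the second is symmetric to it:
$$\lambda(F^jZ/GF^jZ)\leq\delta\rho_j/q,\qquad
\lambda(G^jZ/FG^jZ)\leq\delta\rho_j/q .$$
Consider the filtration
$$Z\supseteq GZ\supseteq FGZ\supseteq FG^2Z\supseteq F^2G^2Z
\supseteq\dots\supseteq F^qG^qZ=0 .$$
The factor $F^jG^jZ/F^jG^{j+1}Z$ is a quotient of $F^jZ/GF^jZ$, and the
next factor is a quotient of $G^{j+1}Z/FG^{j+1}Z$. Therefore
$$\lambda(Z)\leq\frac\delta q\sum_{j=0}^{q-1}(\rho_j+\rho_{j+1}).$$
Since $\varphi_{d-1}$ is monotone, (\ref{upper}) follows from
(\ref{integral}).

To prove (\ref{lowerHK}), put $J=(P+P')M$. By (\ref{lattice}), both
$M/(\fa+J)$ and $M/(\fa'+J)$ have length $\delta$. The sum of the ideals
$\fa+J$ and $\fa'+J$ is $\fa+\fa'$, and their intersection contains $J$.
Thus
$$2\delta-\lambda(Z)\leq\lambda(M/J)=\col(P,u^\delta)
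\leq\frac\delta\mu\col(P,u^\mu)=\delta\,\ep(R).$$
Here we used concavity with $\delta\geq\mu$, and then (\ref{mu}) and
(\ref{basechange}).

It remains to prove (\ref{lowerS}). The ring $R'$ is finite flat over $R$
with Gorenstein closed fiber, so $E'=E\otimes_RR'$ is the injective hull
of $k$ over $R'$. Its submodule $(0:P)$ is the injective hull of $k$ over
the discrete valuation ring $R'/P$. Choose generators $\xi_n$ of the
modules $(0:_{E'}P+(u^n))$ with $u\xi_n=\xi_{n-1}$. By (\ref{mu}), the
element $\xi_\mu$ generates the same submodule as $\xi\otimes1$. Let
$\eta_n$ be the image of $\xi_n$ in $E'\otimes_{R'}M=E\otimes_RM$.

Suppose that $a\in\fa$, say $u^ba\in PM$. Then
$a\eta_\delta=u^ba\,\eta_{\delta+b}=0$. The element $\xi_\delta$ also
lies in $(0:P')$, where it is divisible by every power of $u$. So the
same argument gives $\fa'\eta_\delta=0$. Hence $M\eta_\delta$ is a
quotient of $Z$. Finally,
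$$\lambda(M\eta_n)-\lambda(M\eta_{n-1})
=\lambda\bigl(M/(\Ann\eta_n+uM)\bigr)$$
is nondecreasing in $n$, because the annihilators decrease. Thus
$n\mapsto\lambda(M\eta_n)$ is convex, and it vanishes at $0$. By
(\ref{basechange}),
\[
\lambda(Z)\geq\lambda(M\eta_\delta)\geq\frac\delta\mu\lambda(M\eta_\mu)
=\delta\,\sig(R).\qedhere
\]
\end{proof}

We turn to the sharpness of the constant. If $S$ is regular, then
\begin{equation}\label{regular}
\ep(J;S)=\ell(S/J)
\end{equation}
for every ideal $J$ of finite colength. Indeed, by Theorem~\ref{known}(1)
the maximal ideal has $\ep=1$, so each step of a composition series
changes $\ep$ by at most $1$. For a series which passes through $J$ and
ends at a parameter ideal, the same theorem forces equality at every
step.

\begin{eg}\label{sharp}
Let $p$ be odd and let $q>1$ be a power of $p$. Put
$$O=W[[z_1,\dots,z_d]]/(p-z_1^q),\qquad Q=z_1^2+\dots+z_d^2,\qquad
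R_q=O[\sqrt Q],$$
and take $A=W[[z_2,\dots,z_d]]$. Then $R_q$ is a singular hypersurface
domain of dimension $d$ and multiplicity two. We show that
$$\limsup_{q\to\infty}\ep(R_q)\leq e_{HK}(A_{p,d}),\qquad
\sig(R_q)=2-\ep(R_q).$$
By the theorem of Gessel and Monsky \cite{GM}, it follows that $c_d$
cannot be increased in either inequality of Theorem~\ref{main}.

Let $O'=W[[y_1,\dots,y_d]]/(p-y_1^{q^2})$, with $y_i^q=z_i$. This is a
regular ring of rank $q^d$ over $O$. Let $S$ be a normal module-finite
extension domain containing $O'$, $R_q$ and an element $F$ with $F^q=Q$.
Then $(F-\sum y_i^2)^q\in pS=z_1^qS$, so $F\equiv\sum y_i^2$ modulo
$z_1S$ by normality. Also $\sqrt Q$ divides $F^{(q+1)/2}$ in $S$. Put
$$b_j=\dim_kk[y_1,\dots,y_d]\big/
\bigl(y_1^q,\dots,y_d^q,(\textstyle\sum y_i^2)^j\bigr).$$
Theorem~\ref{known}(2) and (\ref{regular}) give
$$\ep(R_q)=\frac{2\,\ep((z,\sqrt Q);S)}{[S:O]}
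\leq\frac{2\,\ep((z,F^{(q+1)/2});S)}{[S:O]}=\frac{2b_{(q+1)/2}}{q^d}.$$
The Hilbert--Kunz function of the quadric $y_0^2=\sum y_i^2$ takes the
value $b_{(q-1)/2}+b_{(q+1)/2}$ at $q$. Since $b_j$ is concave in $j$,
this value is at least $\frac{q}{q+1}\cdot2b_{(q+1)/2}$. The first
assertion follows.

For the second, use (\ref{relative}) with $J_n=(z_1^n,\dots,z_d^n)$ and
$\Delta_n=(z_1\cdots z_d)^{n-1}\sqrt Q$. Let $M=(R_q)_\perfd$. Monomials
in the $z_i$ filter $M/J_nM$ by $n^d$ quotients of $M/J_1M$. These two
modules have lengths $2n^d$ and $2$. Hence the map $M/J_1M\to M/J_nM$
given by $(z_1\cdots z_d)^{n-1}$ has a kernel of length zero. Every term
of (\ref{relative}) therefore equals the first, which is $2-\ep(R_q)$.
\end{eg}

Huneke and Leuschke \cite{HL} computed the $F$-signature of a Gorenstein
ring with a regular split finite extension by counting free summands. The
same count turns Theorem~\ref{main} into a statement in which no
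perfectoid ring appears. It applies, for instance, to singular rings of
invariants of finite groups, including groups of order divisible by $p$.

\begin{cor}
Let $R$ be a singular ring as in Theorem~\ref{main}, and let
$R\subseteq S$ be a module-finite extension of rank $n$ with $S$ a
regular local ring. Write $S\cong R^a\oplus N$, where $N$ has no nonzero
free summand. Then $a\leq(1-c_d)n$, and $S$ needs at least $(1+c_d)n$
generators as an $R$-module.
\end{cor}

\begin{proof}
By Theorem~\ref{known}(2) and (\ref{regular}), we have
$\ep(J;R)=\ell(S/JS)/n$ for every $\m$-primary ideal $J$. In particular
$\ep(R)=\ell(S/\m S)/n$. By (\ref{relative}), the number $n\,\sig(R)$ is
the colength of the annihilator of $\xi\otimes1\in E\otimes_RS$. This
annihilator is $\m R^a\oplus N$, so $\sig(R)=a/n$. Now apply
Theorem~\ref{main}.
\end{proof}

Both bounds are attained for every $p$ when $d=2$. Take
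$S=W[[x,y]]/(xy-p)$, and let $R$ be its complete subring generated by
$x^2$ and $y^2$ over $W$. Then $S$ has rank two, three generators and one
free summand.

\end{document}
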